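\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mu}{\widetilde{M}}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[BV continuity in every dimension]{BV continuity for the Hardy--Littlewood \\ maximal operators in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
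\subjclass[2020]{42B25, 26A45, 26B30, 46E35}
\keywords{Maximal operators; continuity; bounded variation; Cantor part}

\begin{abstract}
We prove that the uncentered and the centered Hardy--Littlewood maximal operators over balls map $BV(\R^d)$ continuously into itself, for every $d\ge1$. For $d=1$ this settles the last open case of the endpoint continuity program of Carneiro, Madrid and Pierce. We also prove the endpoint gradient bound for the uncentered operator in every dimension, and we show that the centered maximal function has no Cantor part, which answers a question of Lahti and Weigt.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Write $f_B$ for the mean of $f\in L^1_{\rm loc}(\R^d)$ over a Euclidean ball $B$. The centered and the uncentered Hardy--Littlewood maximal functions of $f$ are
$$Mf(x):=\sup_{r>0}|f|_{B(x,r)},\qquad \Mu f(x):=\sup_{B\ni x}|f|_B.$$
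Their regularity theory begins with Kinnunen \cite{Kin}, who showed boundedness on $W^{1,p}(\R^d)$ for $p>1$. Gradients of maximal functions are not sublinear, so continuity is a separate problem. For $p>1$ it was solved by Luiro \cite{Lu1}.

\subsection{The endpoint case $p=1$}
Let $BV(\R^d)$ be the space of real $f\in L^1_{\rm loc}(\R^d)$ with $\var(f):=|Df|(\R^d)<\infty$, normed by
$$\|f\|_{BV}:=\int_{B(0,1)}|f|+\var(f).$$
It contains $W^{1,1}(\R^d)$, and for $d=1$ the norm is equivalent to $|f(-\infty)|+\var(f)$.

Haj\l asz and Onninen \cite{HO} asked whether Kinnunen's gradient bound survives at $p=1$. On the line it does, by Tanaka \cite{Tan} and Aldaz and P\'erez L\'azaro \cite{AP} for $\Mu$, and by Kurka \cite{Kur} for $M$. The centered bound was recently obtained by OpenAI \cite{OAI} in the plane and by Long \cite{Long} for all $d\ge2$. For $\Mu$ and $d\ge2$ it is known for radial functions \cite{Lu2}, for characteristic functions \cite{W1}, and with cubes in place of balls \cite{W2}. To our knowledge the case of balls and general functions has remained open.

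A related problem concerns the Cantor part $D^c$ of the derivative. Extending \cite{GRK2}, Lahti and Weigt \cite{LW} proved that $M$ removes $D^cf$ at the points where $f$ has a non-concave blow-up, and asked whether this condition can be dropped. Long \cite[Corollary 1.2]{Long} identified $D^c(Mf)$ as the restriction of $D^c|f|$ to the contact set, without deciding whether it vanishes.

\subsection{Continuity at the endpoint}
Carneiro, Madrid and Pierce \cite{CMP} proved that $f\mapsto(\Mu f)'$ is continuous from $W^{1,1}(\R)$ to $L^1(\R)$, and listed the analogous problems for other operators and for $BV$. Gonz\'alez-Riquelme and Kosz \cite{GRK} proved that $\Mu$ is continuous on $BV(\R)$, and radial Sobolev functions were treated in \cite{CGM}. For $M$, continuity on $W^{1,1}$ is due to Gonz\'alez-Riquelme \cite{GR} when $d=1$ and to Long \cite{Long} when $d\ge2$. These results leave the following question open, except for $\Mu$ on the line.

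\begin{question}
Are $\Mu$ and $M$ continuous maps from $BV(\R^d)$ to itself?
\end{question}

Our main result gives a complete answer.

\begin{theorem}\label{main}
For every $d\ge1$ the maps $\Mu:BV(\R^d)\to BV(\R^d)$ and $M:BV(\R^d)\to BV(\R^d)$ are continuous.
\end{theorem}

The proof requires solving the two problems of the previous subsection.

\begin{theorem}\label{bound}
For every $d\ge1$ and $f\in BV(\R^d)$ we have $\var(\Mu f)\le C_d\var(f)$.
\end{theorem}

\begin{theorem}\label{cantor}
Let $f\in BV(\R^d)$ and $r_0>0$. Let $G$ be the set of Lebesgue points $y$ of $f$ such that $f_{B(y,r)}\le f^*(y)$ for all $0<r\le r_0$, where $f^*(y)$ is the Lebesgue value. Then $|D^cf|(G)=0$.
\end{theorem}

\begin{corollary}\label{cor}
If $f\in BV(\R^d)$, then $D^c(Mf)=0$ and $\Mu f\in W^{1,1}_{\rm loc}(\R^d)$. The map $f\mapsto\nabla\Mu f$ is bounded and continuous from $BV(\R^d)$, and hence from $W^{1,1}(\R^d)$, to $L^1(\R^d)$.
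\end{corollary}

Theorems \ref{bound} and \ref{cantor} and the uncentered half of Theorem \ref{main} are proved from classical facts alone. The centered half also uses the bounds of Kurka and, for $d\ge2$, of the preprint \cite{Long}; they are stated in Proposition \ref{known}. Table \ref{tab} shows the resulting picture.

\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\centering
\caption{Endpoint continuity of the classical operators on $\R^d$}\label{tab}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & $W^{1,1}$, $d=1$ & $BV$, $d=1$ & $W^{1,1}$, $d\ge2$ & $BV$, $d\ge2$\\ \hline
Centered & YES \cite{GR} & YES: Theorem \ref{main} & YES \cite{Long} & YES: Theorem \ref{main}\\ \hline
Uncentered & YES \cite{CMP} & YES \cite{GRK} & YES: Theorem \ref{main} & YES: Theorem \ref{main}\\ \hline
\end{tabular}
\end{table}

Several ingredients have precedents. Theorem \ref{bound} rests on the fact that a $BV$ function is almost monotone at most places and scales. This is in the spirit of \cite{CKN}, and decompositions of $\nabla f$ into a directed part and a summable error also underlie \cite{OAI,Long}. Charging the level sets of $\Mu f$ to those of $f$ is the strategy of \cite{W1,W2}. Lemma \ref{start} is essentially the blow-up result of \cite{LW}. Apart from the vanishing of the Cantor part, Lemma \ref{structure} is close to results in \cite{Lah,LW,Long}. Derivative formulas as in Lemma \ref{formula} go back to \cite{Lu1,Lu2}, and the subtraction of affine functions is used in \cite{GR}.

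\section{Proof of Theorem \ref{bound}}

\subsection{Preliminaries}
Constants $C,c>0$ depend only on $d$, unless the context shows otherwise. We use the standard theory of $BV$ functions from \cite[Chapters 2 and 3]{AFP}: the coarea formula, slicing, the chain rule and the density theorems for measures. In particular,
$$Df=\nabla f\,dx+D^cf+(f^+-f^-)\,\nu\,\Hd\llcorner J_f,$$
where $J_f$ is the rectifiable jump set and $\nu$ is its normal. The first two terms form the diffuse part $\widetilde Df$. Outside an $\Hd$-null set, which is also $|Df|$-null, every point is a Lebesgue point or a jump point. We also use \emph{locality}: the diffuse parts of two functions agree on the set where their Lebesgue values agree.

The letter $\M$ stands for $M$ or $\Mu$. A closed ball is \emph{admissible} for $x$ if it is centered at $x$, respectively contains $x$. We write $\M_{\le\rho}h(x)$ and $\M_{\ge\rho}h(x)$ for the supremum of $h_B$, \emph{without} absolute values, over the admissible balls of radius at most $\rho$, respectively at least $\rho$.

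If $d=1$, then $\|h\|_\infty\le C\|h\|_{BV}$. If $d\ge2$, there is a constant $c_h$ with $\|h-c_h\|_{d/(d-1)}\le C\var(h)$. Hence $\|\M h\|_{L^1(B(0,R))}\le C_R\|h\|_{BV}$, and for a ball $B$ of radius $r$,
\begin{equation}\label{basic}
|h|_B\le C(1+r^{1-d})\|h\|_{BV},\qquad |h_{B+\xi}-h_B|\le|\xi|\var(h)/|B|.
\end{equation}
So $\M_{\ge\rho}h$ is Lipschitz with constant $C\rho^{-d}\var(h)$, and it depends continuously on $h\in BV(\R^d)$ in the uniform norm. If its value at $x$ is approached by balls with radii tending to infinity, then \eqref{basic} shows that $x$ is a global minimum point. Thus $\nabla\M_{\ge\rho}h=0$ a.e.\ on the set where the supremum is not attained.

For $k\in\Z$ let $t_k:=4^{-k}$ and let $\phi_k$ be the uniform probability density on $B(0,t_k)$. For $l>k$ put
$$\Phi_{k,l}:=\phi_k*\dots*\phi_{l-1},\qquad \Phi_k:=\lim_{l\to\infty}\Phi_{k,l}.$$
These are radially nonincreasing probability densities. They vanish outside $\overline B(0,\frac43t_k)$ and equal $\phi_k$ on $B(0,\frac23t_k)$. The functions $\Phi_k$ are dilates of one another and satisfy $\Phi_k=\Phi_{k,l}*\Phi_l$. They are smooth, since their Fourier transforms decay rapidly.

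Fix $f\in BV(\R^d)$ and let $g_k:=f*\Phi_k$. Choose unit vectors $e_k(z)$ with $\nabla g_k(z)=|\nabla g_k(z)|e_k(z)$, and define
$$\kappa_k(z):=\sum_{l>k}4^{k-l}\int\Phi_{k,l}(z-y)\big(|\nabla g_l(y)|-e_k(z)\cdot\nabla g_l(y)\big)\,dy,\qquad \gamma_k(f):=\int\kappa_k .$$
This quantity measures how far $f$ is from increasing in the direction $e_k(z)$ at scale $t_k$. It is summable over the scales.

\begin{lemma}\label{sum}
We have $\sum_k\gamma_k(f)\le\var(f)$. If $f_j\to f$ in $BV(\R^d)$, then
$$\lim_{m\to\infty}\limsup_{j\to\infty}\sum_{|k|\ge m}\gamma_k(f_j)=0.$$
\end{lemma}
\begin{proof}
Let $N_k:=\|\nabla g_k\|_1\le\var(f)$. Since $\nabla g_k=\Phi_{k,l}*\nabla g_l$, the sequence $N_k$ is nondecreasing, and the integral in the definition of $\kappa_k$ equals $\Phi_{k,l}*|\nabla g_l|(z)-|\nabla g_k(z)|$. Therefore
$$\gamma_k(f)=\sum_{l>k}4^{k-l}(N_l-N_k),\qquad \sum_k\gamma_k(f)=\tfrac49(N_{\infty}-N_{-\infty}).$$
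Each $N_k$, including $k=\pm\infty$, is a $1$-Lipschitz function of $f$. So every $\gamma_k$, and also their sum, is continuous on $BV(\R^d)$. This gives the second claim.
\end{proof}

\begin{lemma}\label{mono}
Let $\eta>0$, $|\xi|\le t_k/4$ and $\xi\cdot e_k(z)\ge\eta t_k$. Then
$$\int_{B(z,t_k/4)}\big(f(y)-f(y+\xi)\big)_+\,dy\le C_\eta\, t_k^{d+1}\kappa_k(z).$$
\end{lemma}
\begin{proof}
By scaling we may take $k=0$. Write $e:=e_0(z)$ and $E_l:=\int_{B(z,2/3)}(|\nabla g_l|-e\cdot\nabla g_l)$, so that $\sum_{l\ge1}4^{-l}E_l\le C\kappa_0(z)$. Choose $m$ with $4^m\eta\ge16$.

Suppose that $w\cdot e\ge4^{-m}|w|$. If $w\cdot p<0$, then $|p/|p|-e|\ge4^{-m}$. Hence $-w\cdot p\le C_\eta|w|(|p|-e\cdot p)$ for all $p\in\R^d$. Integrating along segments, we get
\begin{equation}\label{step}
\int_A\big(g_l(y)-g_l(y+w)\big)_+\,dy\le C_\eta|w|E_l\qquad\text{if }A+[0,1]w\subset B(z,\tfrac23).
\end{equation}
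For $l\ge m$ put $\xi_l:=4^{m-l-1}\xi$. With convergence in $L^1_{\rm loc}$,
\begin{align*}
f(y)-f(y+\xi)&=\sum_{l\ge m}\big[g_{l+1}(y+\xi_{l+1})-g_l(y+\xi_l)\big]+\big[g_m(y+\xi_m)-g_m(y+\xi-\xi_m)\big]\\
&\quad+\sum_{l\ge m}\big[g_l(y+\xi-\xi_l)-g_{l+1}(y+\xi-\xi_{l+1})\big].
\end{align*}
The middle bracket is handled by \eqref{step} with $w=\xi/2$. Since $g_l=\phi_l*g_{l+1}$, the $l$-th bracket in either sum is an average of differences $g_{l+1}(y')-g_{l+1}(y'+w)$ with $|w-\frac34\xi_l|\le4^{-l}$. These vectors satisfy $w\cdot e\ge4^{-l}$ and $|w|\le4^{m-l}$, and the segments involved stay in $B(z,\frac23)$. By \eqref{step}, the integral in the statement is at most $C_\eta\sum_{l\ge m}4^{-l}E_l$.
\end{proof}

For a Borel set $U\subset\R^d\times\R$ define
$$\Gamma_f(U):=\int_\R\big|D\one_{\{f>\lambda\}}\big|\big(\{y:(y,\lambda)\in U\}\big)\,d\lambda .$$
By the coarea formula, $\Gamma_f(A\times\R)=|Df|(A)$. The next lemma counts crossings along lines.

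\begin{lemma}\label{lines}
Let $v$ be Lipschitz, $|\theta|=1$, and let $A$ be a Borel set. Suppose that each $x\in A$ is the initial point of a segment $I_x=[x,x+s_x\theta]$, $s_x>0$, on which $v\ge v(x)$.
\begin{enumerate}
\item[(i)] If $s_x=s$ for all $x$, $A$ lies in a ball of radius $4s$, and $v(A)$ lies in an interval of length $\eps$, then $\int_A|\partial_\theta v|\le C\eps s^{d-1}$.
\item[(ii)] Let $U$ be closed. Suppose that for all $x\in A$ we have $f(x)<v(x)$, $f>v(x)$ on a subset of $I_x$ of positive length, and $I_x\times\{v(x)\}\subset U$. Then $\int_A|\partial_\theta v|\le\Gamma_f(U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a line $\ell$ parallel to $\theta$. Then $\int_{A\cap\ell}|\partial_\theta v|=\int n(\lambda)\,d\lambda$, where $n(\lambda)$ counts the points $x\in A\cap\ell$ with $v(x)=\lambda$ at which $\partial_\theta v$ exists and is nonzero. At such a point $\partial_\theta v>0$, so $v<\lambda$ just before $x$. Hence the segments $I_x$ of these points are pairwise disjoint. In case (i) this gives $n(\lambda)\le9$, and we integrate over the lines.

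In case (ii), for almost every $\ell$ the restriction $f|_\ell$ agrees a.e.\ with a function of bounded variation. After removing a null set from $A\cap\ell$, we may assume that this function is continuous and smaller than $v$ at the points of $A\cap\ell$. Then $\one_{\{f>\lambda\}}|_\ell$ has variation at least $1$ inside each of the segments counted by $n(\lambda)$. Integration over $\lambda$ and over the lines gives the claim.
\end{proof}

We can now prove the key estimate. Its localized form will be needed for continuity.

\begin{proposition}\label{key}
Let $\rho>0$, $v:=\Mu_{\ge\rho}f$, $I\subset\Z$, and let $U\subset\R^d\times\R$ be closed. Let $X\subset\{f<v\}$ be a Borel set with the following property. For each $x\in X$ there is $k\in I$ such that the supremum $v(x)$ is attained at a ball $B_x$ with radius in $[t_k/400,t_k/100]$, and $\overline B(x,t_k)\times\{v(x)\}\subset U$. Then
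$$\int_X|\nabla v|\le C\sum_{k\in I}\gamma_k(f)+C\,\Gamma_f(U).$$
\end{proposition}
\begin{proof}
We will use twice that $\int_\Theta|\theta\cdot p|\,d\theta\ge c'|p|$ for every set $\Theta\subset S^{d-1}$ of measure at least $c$.

For $k\in I$ divide $\R^d$ into congruent closed cubes of diameter $10^{-6}t_k$. Divide $[t_k/400,t_k/100]\cap[\rho,\infty)$ into a bounded number of closed intervals of length at most $10^{-6}t_k$. A \emph{class} $\mathcal C$ consists of the balls with center in one such cube and radius in one such interval. Pick a point $z$ in the cube at which $\kappa_k$ does not exceed its mean over the cube. Set $e:=e_k(z)$ and $\eps:=C_0t_k\kappa_k(z)$, where $C_0$ is a large dimensional constant. Then
\begin{equation}\label{classes}
\sum_{\mathcal C}\eps\, t_k^{d-1}\le C\sum_{k\in I}\gamma_k(f).
\end{equation}
Let $B^*$ maximize $f_B$ over $\mathcal C$, and put $b:=f_{B^*}$. Let $X_{\mathcal C}$ be the set of $x\in X$ for which the hypothesis holds with this $k$ and some $B_x\in\mathcal C$. Note that $v\ge v(x)$ on $B_x$. While working with one class, we normalize $B^*$ to be the closed unit ball. Then $100\le t_k\le400$, and the center and radius of any ball in $\mathcal C$ are within $10^{-3}$ of those of $B^*$.

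\emph{High points.} Consider the points $x\in X_{\mathcal C}$ with $b-\eps\le v(x)\le b$. If $\theta$ makes an angle of at most $\pi/3$ with the direction from $x$ to the center of $B_x$, then $[x,x+\theta/2]\subset B_x$. Apply Lemma \ref{lines}(i) for each $\theta$ and integrate in $\theta$. The integral of $|\nabla v|$ over these points is then at most $C\eps t_k^{d-1}$, and we sum by \eqref{classes}.

\emph{Low points.} By Lemma \ref{mono} with $\eta=10^{-6}$,
\begin{equation}\label{shift}
\int_{B^*}\big(f(y)-f(y+\xi)\big)_+\,dy\le C\eps/C_0\qquad\text{if }|\xi|\le25\text{ and }\xi\cdot e\ge10^{-3}.
\end{equation}
So $f_{B^*+\xi}\ge b-\eps$ for these $\xi$. Since $y\in B^*+(y+e)$, it follows that
$$v\ge b-\eps\quad\text{on}\quad W:=\{y:|y|\le20,\ y\cdot e\ge-1+10^{-3}\}.$$
Next let $F:=\{y\in W:y\cdot e\ge2\}$. Integrating \eqref{shift} in $\xi$ gives
$$\int_F(b-f)_+\le\frac1{|B^*|}\int_{B^*}\int_F\big(f(y)-f(y')\big)_+\,dy'\,dy\le C\eps/C_0 .$$
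Hence $|F\cap\{f<b-\eps\}|\le C/C_0$; this set is null if $\eps=0$.

Let $x\in X_{\mathcal C}$ with $v(x)<b-\eps$. Then $x\notin W$ and $|x|\le1.002$, which forces $|x+e|<1/10$. Let $\theta$ be a unit vector with $|\theta-e|\le1/4$. We have $x+\theta\in B_x$, $x+s\theta\in W$ for $1\le s\le5$, and $x+s\theta\in F$ for $4\le s\le5$. Thus $v\ge v(x)$ on $[x,x+5\theta]$. If $C_0$ is large, polar coordinates show that for at least half of these $\theta$ we have $f\ge b-\eps>v(x)$ on a subset of this segment of positive length.

So every low point, whatever its class, satisfies the hypotheses of Lemma \ref{lines}(ii) for a set of directions of measure at least $c$. For each $\theta$ apply that lemma once, to the low points of all classes together, and integrate in $\theta$. The low points contribute at most $C\,\Gamma_f(U)$.
\end{proof}

\subsection{Proof of Theorem \ref{bound}}
Since $\var(|f|)\le\var(f)$, we may assume that $f\ge0$. Let $v:=\Mu_{\ge\rho}f$. Apply the chain rule, Proposition \ref{key} with $I=\Z$ and $U=\R^d\times\R$, and Lemma \ref{sum}. This gives
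$$\var\big(\max\{f,v\}\big)\le\var(f)+\int_{\{f<v\}}|\nabla v|\le C\var(f).$$
As $\rho\to0$, the function $\max\{f,v\}$ increases a.e.\ to $\Mu f\in L^1_{\rm loc}$. The theorem follows from the lower semicontinuity of the variation. \qed

\section{Proof of Theorem \ref{cantor}}

\subsection{Preliminaries}
Given a unit vector $e$, a function $h$ and a Borel set $K$ of Lebesgue points of $h$, we call the positive measure
$$\tau:=|Dh|-e\cdot Dh+|Dh|\llcorner(\R^d\setminus K)$$
the \emph{defect} of $(h,K)$. The following compactness lemma will be used twice.

\begin{lemma}\label{compact}
Let $h_n$ be bounded in $L^1(\Omega)$ and in variation on an open ball $\Omega$. Suppose that the defects of $(h_n,K_n)$ satisfy $\tau_n(\Omega)\to0$. Along a subsequence, $h_n\to\psi(x\cdot e)$ in $L^1(\Omega)$ with $\psi$ nondecreasing and right-continuous, and $|Dh_n|$ converges weakly to the variation measure of the limit.

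Suppose also that $V_n$ are uniformly Lipschitz on $\Omega$, that $\partial_eV_n\ge-o(1)$ uniformly, and that $V_n\le h_n^*$ on $K_n\cap\Omega$. If $x,x+se\in\Omega$, $s>0$, and $\psi$ is not constant on $(x\cdot e,x\cdot e+s)$, then $\limsup_nV_n(x)\le\psi(x\cdot e)$.
\end{lemma}
\begin{proof}
The component of $Dh_n$ orthogonal to $e$ has mass at most $(2|Dh_n|(\Omega)\tau_n(\Omega))^{1/2}$, and $|Dh_n|-e\cdot Dh_n\to0$. Together with compactness in $L^1$, this gives the first part.

Suppose that $\limsup V_n(x)>\lambda>\psi(x\cdot e)$. Along a subsequence, $V_n>\lambda$ on a fixed convex open neighborhood $T\subset\Omega$ of $[x,x+se]$. Then $h_n^*>\lambda$ on $T\cap K_n$, so
$$|D\min\{h_n,\lambda\}|(T)\le|Dh_n|(T\setminus K_n)\to0.$$
Hence $\min\{\psi,\lambda\}$ is constant on $(x\cdot e,x\cdot e+s)$. The constant is $\psi(x\cdot e)<\lambda$, so $\psi$ itself is constant there, a contradiction.
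\end{proof}

Assume from now on that Theorem \ref{cantor} fails. Then there is a Borel set $K\subset G$ with $|K|=0$ and $|Df|(K)>0$. A \emph{rescaling} of $f$ is a function $h(x)=a\,(f(x_0+rx)-b)$ with $a>0$ and $0<r\le r_0$. Its defect is taken with respect to $K_h:=(K-x_0)/r$. Since $\Phi_k$ is an average of uniform densities on centered balls,
\begin{equation}\label{super}
h*\Phi_k\le h^*\quad\text{on }K_h,\qquad k\ge1.
\end{equation}

\begin{lemma}\label{start}
There are a unit vector $e$ and rescalings $h_n$ of $f$ such that $h_n\to x\cdot e$ in $L^1(B(0,2))$, $|Dh_n|(B(0,2))\le C$, and $\tau_n(B(0,2))\to0$.
\end{lemma}
\begin{proof}
Take a $|Df|$-typical point $x_0\in K$ and let $e$ be the value of $dDf/d|Df|$ there. The defect of $(f,K)$ on $B(x_0,r)$ is $o(|Df|(B(x_0,r)))$. Since $|Df|(B(x_0,r))$ is not $o(r^d)$, there are radii $r_n\to0$ with $|Df|(B(x_0,4r_n))\le C|Df|(B(x_0,r_n))$. Normalize the corresponding rescalings to have mean zero on $B(0,4)$ and variation $1$ on $B(0,1)$. By Lemma \ref{compact}, a subsequence converges on $B(0,4)$ to $\psi(x\cdot e)$, and $\psi$ is not constant on $(-2,2)$.

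Fix $k\ge1$ and $|s|<2$. We claim that the convolution of $\psi(x\cdot e)$ with $\Phi_k$ is at most $\psi(s)$ at the point $se$. If $\psi$ is constant on $(s,5/2)$, this follows from monotonicity. Otherwise it follows from \eqref{super} and Lemma \ref{compact}, applied on $B(0,3)$ with $V_n=h_n*\Phi_k$. Divide the resulting inequality by $t_k^2$ and let $k\to\infty$. We obtain $\psi''\le0$ on $(-2,2)$ in the sense of distributions.

Being concave and nonconstant, $\psi$ has a point $s_0\in(-2,2)$ with $\psi'(s_0)>0$. The functions $(\psi(s_0+\eps x\cdot e)-\psi(s_0))/(\eps\psi'(s_0))$ converge to $x\cdot e$ as $\eps\to0$, and so do their gradients. A diagonal sequence of rescalings has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{cantor}}
We show that for large $n$ the function $h_n$ keeps a positive slope at all scales on a set of positive Lebesgue measure, which is incompatible with $|K|=0$. The parameters are chosen in the following order: $N$ large, $\sigma<1/100$ small, $\eta$ small, $k_0$ with $t_{k_0}\le\sigma$, and $n$ large. Write
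$$h:=h_n,\qquad\mu:=|Dh|,\qquad\tau:=\tau_n,\qquad g_k:=h*\Phi_k,\qquad w_k:=g_k-h.$$

\emph{Step 1: a stopping rule.} Call a pair $(y,k)$ with $|y|\le1$ and $k\ge k_0$ \emph{bad} if at least one of the following holds:
\begin{equation}\label{bad}
\mu(B(y,2t_k))>Nt_k^d,\qquad\tau(B(y,2t_k))>\eta t_k^d,\qquad\partial_eg_k(y)<\tfrac12 .
\end{equation}
Almost every $y\in B(0,1)$ belongs to a bad pair. Indeed, if $|\nabla h(y)|<1/2$, the third condition holds for large $k$. Otherwise the second one does, because $|K_h|=0$ implies $\tau\ge|\nabla h|\,dx$. Define
$$\delta(x):=\sup\{t_k-|x-y|/100:(y,k)\text{ is bad}\}.$$
This function is $\frac1{100}$-Lipschitz and positive a.e.\ in $B(0,1)$. Moreover,
\begin{equation}\label{notbad}
(y,k)\text{ is not bad if }t_k>2\delta(x)\text{ and }|x-y|\le50t_k.
\end{equation}
As $n\to\infty$ we have $|Dh_n|\rightharpoonup dx$, and $\nabla g_k\to e$ uniformly on $\overline B(0,1)$ for each fixed $k$. So for large $n$ all bad pairs have large $k$. In particular, we may assume that $\sup\delta$ is as small as we like and that $\partial_eg_{k_0}\ge3/4$ on $B(0,1)$.

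\emph{Step 2: the positive part of $w_k$.} We claim that if $\eta$ is small in terms of $N$ and $\sigma$, then
\begin{equation}\label{leaf}
\int_{B(x,\delta(x))}(w_k)_+\le\sigma^2\delta(x)^{d+1}\qquad\text{whenever }|x|<\tfrac34,\ \delta(x)>0,\ k\ge k_0,\ t_k\ge\sigma\delta(x)/4.
\end{equation}
Write $\delta=\delta(x)$ and choose $l$ with $2\delta<t_l\le8\delta$. By \eqref{notbad},
$$\mu(B(x,100\delta))\le CN\delta^d,\qquad\tau(B(x,100\delta))\le C\eta\delta^d,\qquad\partial_eg_l(x+20\delta e)\ge\tfrac12.$$
On $B(x,40\delta)$ we also have $|\nabla g_k|\le CN\sigma^{-d}$ and $\partial_eg_k\ge-C\eta\sigma^{-d}$. This follows from \eqref{notbad} if $t_k>2\delta$, and from the first two inequalities above if $t_k\le2\delta$.

Suppose that \eqref{leaf} fails along a sequence $\eta\to0$, with any choices of the remaining data. Map $B(x,40\delta)$ to $\Omega=B(0,40)$, subtract the mean of $h$ on this ball from $h$ and from $g_k$, and divide both by $\delta$. By \eqref{super}, Lemma \ref{compact} applies, with $V$ the rescaled $g_k$. The bound on $\partial_eg_l$ shows that the limit profile $\psi$ is not constant on $(9,31)$. Taking $s=35$, we get $\limsup V(y)\le\psi(y\cdot e)$ for all $y\in B(0,1)$. The functions $V$ are uniformly Lipschitz, hence uniformly bounded above on $B(0,1)$. So the integral of the rescaled $(w_k)_+$ over $B(0,1)$ tends to zero. This contradiction proves \eqref{leaf}.

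\emph{Step 3: the negative part of $w_k$.} Let $\zeta(s):=\min\{1,(2-s)_+\}$. Let $0\le\chi\le1$ be a fixed smooth function, equal to $1$ on $B(0,\frac12)$ and supported in $B(0,\frac34)$. Put $\chi_k:=\chi\,\zeta(\sigma\delta/t_k)$.

By Vitali's lemma, $B(0,\frac34)$ is covered a.e.\ by balls $B(x_i,\delta(x_i))$ with $|x_i|<\frac34$ and $\sum_i\delta(x_i)^d\le C$. On the $i$-th ball, $\chi_k$ vanishes unless $t_k\ge\sigma\delta(x_i)/4$. So \eqref{leaf} gives
\begin{equation}\label{plus}
\sum_{k\ge k_0}\frac1{t_k}\int\chi_k(w_k)_+\le C\sigma .
\end{equation}
Since $\Phi_k$ is even,
$$\int\chi_kw_k=\frac12\iint\Phi_k(\xi)\big(\chi_k(x)-\chi_k(x+\xi)\big)\big(h(x+\xi)-h(x)\big)\,dx\,d\xi .$$
The first difference is $O(t_k)$, except where $\frac12\le\sigma\delta(x)/t_k\le3$; there it is $O(t_k+\sigma)$. With $Z_k:=B(0,1)\cap\{\frac14\le\sigma\delta/t_k\le4\}$ we obtain
$$\Big|\int\chi_kw_k\Big|\le Ct_k^2\,\mu(B(0,2))+C\sigma t_k\,\mu(Z_k).$$
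Each point lies in at most three of the sets $Z_k$. Using $|w_k|=2(w_k)_+-w_k$ and \eqref{plus}, we conclude that
\begin{equation}\label{besov}
\sum_{k\ge k_0}\frac1{t_k}\int\chi_k|w_k|\le C\sigma,
\end{equation}
with $C$ independent of $N$ and $\eta$.

\emph{Step 4: the contradiction.} For a.e.\ $x\in B(0,\frac14)$ choose a bad pair with $t_k-|x-y|/100\ge\delta(x)/2>0$. Then $\delta(y)\le2t_k$, $|y|<\frac13$ and $x\in B(y,200t_k)$. By Vitali's lemma we can select pairs $(y_i,k_i)$ among these such that the balls $B(y_i,200t_{k_i})$ are disjoint and $\sum_it_{k_i}^d\ge c$. The pairs satisfying the first or the second condition in \eqref{bad} contribute at most $C/N+\tau(B(0,2))/\eta$ to this sum.

Let $(y,k)$ be a selected pair satisfying the third condition. The identity $g_{l+1}-g_l=\Phi_l*w_{l+1}-\Phi_{l+1}*w_l$ gives
$$\frac14\le\sum_{l=k_0}^{k-1}|\nabla g_{l+1}(y)-\nabla g_l(y)|\le C\sum_{l=k_0}^{k-1}t_l^{-d-1}\int_{B(y,2t_l)}\big(|w_l|+|w_{l+1}|\big).$$
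On $B(y,2t_l)$ we have $\delta\le t_l$, so $\chi_l=\chi_{l+1}=1$ there. Hence the function
$$P(y'):=\sum_{l\ge k_0}t_l^{-d-1}\int_{B(y',3t_l)}\big(\chi_l|w_l|+\chi_{l+1}|w_{l+1}|\big)$$
is at least $c$ on $B(y,t_k)$. By \eqref{besov}, $\int P\le C\sigma$, so the pairs of the third kind contribute at most $C\sigma$. Altogether
$$c\le C/N+C\sigma+\tau(B(0,2))/\eta,$$
which is false for our choice of parameters. \qed

\section{Proof of Theorem \ref{main}}

\subsection{Preliminaries}
We start with the known bounds for the centered operator.

\begin{proposition}[{\cite[Theorem 1.2]{Kur}, \cite[Theorem 1.1]{Long}}]\label{known}
If $d=1$ and $g$ has bounded variation, then $\var(Mg)\le C\var(g)$. If $d\ge2$, $g\in BV(\R^d)\cap L^1(\R^d)$ is real-valued and $0<a\le b<\infty$, then $x\mapsto\sup_{a\le r\le b}g_{B(x,r)}$ is Lipschitz and has variation at most $C_d\var(g)$.
\end{proposition}

\begin{lemma}\label{local}
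For every real $h\in BV_{\rm loc}(\R^d)$,
\begin{equation}\label{loc1}
|D(M_{\le s}h)|(B(x_0,s))\le C|Dh|(B(x_0,3s)).
\end{equation}
If $0\le f\in BV(\R^d)$, then $Mf\in BV(\R^d)$, and for every open set $U\ne\R^d$,
\begin{equation}\label{loc2}
\int_{\{x\in U:\ Mf(x)=M_{\le\dist(x,U^c)/10}f(x)\}}|\nabla Mf|\le C|Df|(U).
\end{equation}
\end{lemma}
\begin{proof}
Let $d\ge2$. Subtract from $h$ its mean on $B(x_0,3s)$ and multiply by a cutoff which equals $1$ on $B(x_0,2s)$ and is supported in $B(x_0,3s)$. Then \eqref{loc1} follows from the Poincar\'e inequality and Proposition \ref{known}, with $b=s$ and $a\to0$.

Let $d=1$ and $a:=|Dh|(B(x_0,3s))$. After adding a constant, $a\le h\le2a$ on $B(x_0,3s)$. For $x_1\in B(x_0,s)$ put $g:=h\one_{B(x_1,s/4)}$. Averages of $g$ with radius at least $s$ are at most $a/2$. So on $B(x_1,s/8)\cap B(x_0,s)$ we have
$$M_{\le s}h=\max\Big\{Mg,\ \sup_{s/8\le r\le s}h_{B(\cdot,r)}\Big\}.$$
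The last function is $Ca/s$-Lipschitz and $\var(g)\le5a$. This gives \eqref{loc1}.

Letting $s\to\infty$ shows that $Mf\in BV(\R^d)$. For \eqref{loc2}, cover $U$ by Whitney balls $B(x_i,s_i)$ with $s_i=\dist(x_i,U^c)/8$, whose triples have bounded overlap. On the part of the domain of integration lying in $B(x_i,s_i)$ we have $Mf=M_{\le s_i}f$. Apply locality and \eqref{loc1}, and sum.
\end{proof}

It is enough to prove convergence along a subsequence of any given convergent sequence. So from now on we assume that $\|f_j-f\|_{BV}\le4^{-j}$. Put
$$H:=\sum_j2^j|f_j-f|,\qquad Q(y):=MH(y)+\sup_{j,r}\,2^jr^{1-d}|D(f_j-f)|(B(y,r)).$$

\begin{lemma}\label{modulus}
We have $Q<\infty$, and hence $\M(f_j-f)\to0$, outside an $\Hd$-null set. Moreover, $|f_j|\to|f|$ in $BV(\R^d)$.
\end{lemma}
\begin{proof}
Since $H\in BV(\R^d)$, the function $MH$ is finite at all Lebesgue points and jump points of $H$. The finite measure $\sum_j2^j|D(f_j-f)|$ has finite upper $(d-1)$-density $\Hd$-a.e. Since $\Mu\le2^dM$, this proves the first claim. In particular, the Lebesgue values and the one-sided traces of $f_j$ converge $\Hd$-a.e.\ to those of $f$.

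By the chain rule, $\widetilde D|f_j|=\sgn(f_j^*)\widetilde Df_j$, and $\widetilde Df$ gives no mass to $\{f^*=0\}$. So the diffuse parts converge in total variation, by dominated convergence. Outside $J_f$, the jump part of $D|f_j|$ has mass at most $\var(f_j-f)$. On $J_f$ its density $|f_j^+|-|f_j^-|$ converges a.e.\ and is dominated by $|f_j^+-f_j^-|$, which converges in $L^1(\Hd\llcorner J_f)$. So the jump parts converge as well.
\end{proof}

Passing to a further subsequence, we may therefore assume that $f,f_j\ge0$. Write $u:=\M f$ and $u_j:=\M f_j$. These functions are defined at every point, and they belong to $BV(\R^d)$ by Theorem \ref{bound} and Lemma \ref{local}. An admissible ball $B$ is \emph{optimal} for $f$ at $x$ if $f_B=u(x)$. The next lemma is where Theorem \ref{cantor} enters.

\begin{lemma}\label{structure}
We have
$$Du=\nabla u\,dx+\big(\max\{f^+,u\}-\max\{f^-,u\}\big)\,\nu\,\Hd\llcorner J_f .$$
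If $\M=\Mu$, the second term vanishes. In both cases the singular part of $Du_j$ converges in total variation to that of $Du$.
\end{lemma}
\begin{proof}
Let $y$ be a jump point or a Lebesgue point of $f$. Let $F_y$ equal $f^\pm(y)$ on the half-space $\{\pm(x-y)\cdot\nu>0\}$, with $f^\pm=f^*$ in the second case. We claim that $u$ has the approximate limit $\max\{f^\pm(y),u(y)\}$ at $y$ from the corresponding side.

The lower bound holds because $u$ is lower semicontinuous and $u\ge f$ a.e. For the upper bound, let $s<\rho$. On $B(y,s)$,
$$u\le\max\Big\{\M_{\ge\rho}f,\ \M F_y+C\sup_{r\le3\rho}|f-F_y|_{B(y,r)}+\M\big((f-F_y)\one_{B(y,3s)}\big)\Big\}.$$
The function $\M_{\ge\rho}f$ is continuous and at most $u(y)$ at $y$. Also $u(y)\ge(f^+(y)+f^-(y))/2$, and $u(y)\ge\max f^\pm(y)$ if $\M=\Mu$. Hence $\M F_y\le\max\{f^\pm(y),u(y)\}$ on the corresponding side. By the weak $(1,1)$ inequality, the last term exceeds a given $\eps>0$ only on a set of measure $o(s^d)$. Letting $s\to0$ and then $\rho\to0$ proves the claim.

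This identifies the jump part, and shows that $u^*=u$ at $\Hd$-a.e.\ Lebesgue point of $f$. At such a point either $u=\M_{\ge1/n}f$ for some $n$, or $u=f^*$. The functions $\M_{\ge1/n}f$ are Lipschitz, and $|D^cf|(\{u=f^*\})=0$ by Theorem \ref{cantor}. So $D^cu=0$ by locality.

The jump density of $u_j$ is dominated by $|f_j^+-f_j^-|$ and converges $\Hd$-a.e.\ on $J_f$. The last assertion follows as in Lemma \ref{modulus}.
\end{proof}

A \emph{similarity field} is a vector field $Y(y)=b+ay+Ay$ with $b\in\R^d$, $a\in\R$ and $A$ antisymmetric.

\begin{lemma}\label{formula}
The following statements hold for a.e.\ $x$.
\begin{enumerate}
\item[(i)] For every ball $B$ optimal for $f$ at $x$ and every similarity field $Y$,
\begin{equation}\label{grad}
\Big||B|\,Y(x)\cdot\nabla u(x)-\int_BY\cdot dDf\Big|\le\int_{\partial B}|Y|\,d|Df| .
\end{equation}
\item[(ii)] If, along a subsequence, balls $B_j$ optimal for $f_j$ at $x$ converge to a ball $B$ of positive finite radius, then $\nabla u_j(x)\to\nabla u(x)$ along that subsequence.
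\end{enumerate}
\end{lemma}
\begin{proof}
(i) By locality we may assume the following: whenever $\rho$ is rational and $u(x)=\M_{\ge\rho}f(x)$, the function $\M_{\ge\rho}f$ is differentiable at $x$ with gradient $\nabla u(x)$. Take such a $\rho$ below the radius of $B$, and let $T_s$ be the flow of $Y$. The ball $T_sB$ is admissible for $T_sx$. So $\M_{\ge\rho}f(T_sx)\ge f_{T_sB}$ for small $|s|$, with equality at $s=0$. For smooth $f$, the derivative of $f_{T_sB}$ in $s$ is $(Y\cdot\nabla f)_{T_sB}$. By mollification, for general $f$ we get
$$f_{T_sB}-f_B=\frac s{|B|}\Big(\int_BY\cdot dDf+E(s)\Big),\qquad\limsup_{s\to0}|E(s)|\le\int_{\partial B}|Y|\,d|Df|.$$
Using both signs of $s$ gives \eqref{grad}.

(ii) Since $\M(f_j-f)(x)\to0$, the ball $B$ is optimal for $f$. By (i) and the convergence of $Df_j$ in total variation, $Y(x)\cdot\nabla u_j(x)\to Y(x)\cdot\nabla u(x)$ whenever $Y$ vanishes $|Df|$-a.e.\ on $\partial B$. If $|Df|(\partial B)=0$, constant fields finish the proof. If $\M=\Mu$ and $x$ is interior to $B$, then $x$ is a local minimum point of $u$, and of $u_j$ for large $j$, so all the gradients vanish.

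It remains to consider the case where $|Df|(\partial B)>0$ and $x$ is the center of $B$ or lies on $\partial B$. If $d\ge2$, only countably many spheres carry $|Df|$-mass, so this concerns a null set of $x$. If $d=1$, discard the jump points of $f$ and the midpoints of pairs of them. Then exactly one endpoint $p$ of $B$ is a jump point, $p\ne x$, and we take $Y(y)=y-p$.
\end{proof}

We now reduce the theorem to two estimates, for small and for large radii. Define
$$S_j(\rho):=\{u_j=\M_{\le\rho}f_j\},\qquad L_j(R):=\{u_j=\M_{\ge R}f_j\},$$
and define $S(\rho)$ and $L(R)$ in the same way for $f$. By Lemma \ref{modulus}, a.e.\ point that lies in infinitely many of the sets $S_j(\rho)$ lies in $S(\rho)$, and similarly for $L(R)$.

\begin{proposition}\label{reduction}
We have $\nabla u_j\to\nabla u$ in $L^1(\R^d)$, provided that
\begin{gather}
\lim_{\rho\to0}\limsup_{j\to\infty}\int_{S_j(\rho)}|\nabla u_j-\nabla f|=0,\label{S}\\
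\lim_{R\to\infty}\limsup_{j\to\infty}\int_{L_j(R)}|\nabla u_j|=0.\label{L}
\end{gather}
\end{proposition}
\begin{proof}
A point outside $S_j(\rho)\cup L_j(R)$ has an optimal ball for $f_j$ with radius in $(\rho,R)$. There $|\nabla u_j(x)|\le C\rho^{-d}|Df_j|(B(x,2R))$ by \eqref{grad}, and these majorants converge in $L^1$. By Lemma \ref{formula}(ii) and dominated convergence, the integral of $|\nabla u_j-\nabla u|$ over this set tends to zero.

By Fatou's lemma,
$$\limsup_j\int_{S_j(\rho)}|\nabla f-\nabla u|\le\int_{S(\rho)}|\nabla f-\nabla u|,\qquad\limsup_j\int_{L_j(R)}|\nabla u|\le\int_{L(R)}|\nabla u|.$$
As $\rho\to0$, the sets $S(\rho)$ decrease to a set on which $u=f$ a.e. As $R\to\infty$, the sets $L(R)$ decrease to a subset of $\{u=\inf u\}$. By locality both right-hand sides tend to zero, and the claim follows.
\end{proof}

\subsection{The uncentered operator}

\begin{proposition}\label{unc}
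If $\M=\Mu$, then \eqref{S} and \eqref{L} hold.
\end{proposition}
\begin{proof}
We begin with three observations. First, for a.e.\ $\lambda$ we have $\one_{\{f_j>\lambda\}}\to\one_{\{f>\lambda\}}$ in $L^1_{\rm loc}$. So $\Gamma_f(U)\le\liminf\Gamma_{f_j}(U)$ for open $U$. Since the total masses converge,
\begin{equation}\label{usc}
\limsup_j\Gamma_{f_j}(U)\le\Gamma_f(U)\qquad\text{for closed }U.
\end{equation}

Second, $\nabla u=\nabla f=0$ a.e.\ on $\{u=f\}$, and likewise for $f_j$. Indeed, let $f$ be differentiable in the $L^1$ sense at $x$ with $\nabla f(x)\ne0$. Then $f_B>f(x)$ for the ball $B=\overline B(x+s\nabla f(x),s|\nabla f(x)|)$ and small $s>0$.

Third,
\begin{equation}\label{above}
\Gamma_f\big(\{(y,\lambda):\lambda\ge u(y)\}\big)=0 .
\end{equation}
To see this, note that for a.e.\ $\lambda$ the measure $|D\one_{\{f>\lambda\}}|$ is $\Hd$ restricted to the essential boundary of $\{f>\lambda\}$. If $y$ is a Lebesgue point on this boundary, then $\lambda=f^*(y)$, so $\lambda\ge u(y)$ forces $u(y)=f^*(y)$. The set of such $y$ is $|Df|$-null, by the second observation and Theorem \ref{cantor}. If $y\in J_f$ is on this boundary, then $\lambda\ge u(y)$ forces $\lambda=\max f^\pm(y)$. These pairs form a $\Gamma_f$-null set by Fubini's theorem, because $\Hd$ is $\sigma$-finite on $J_f$.

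We prove \eqref{S}. By the second observation and Fatou's lemma, $\lim_{\rho\to0}\limsup_j\int_{S_j(\rho)}|\nabla f|=0$. So we only need to estimate $|\nabla u_j|$ on $S_j(\rho)\cap\{u_j>f_j\}$. Almost every point of this set has an optimal ball of radius at most $\rho$. Fix $\eps>0$ and let
$$U_\eps:=\{(y,\lambda):\lambda\ge\Mu_{\ge\eps}f(y)-\eps\}.$$
If $\rho$ is small and $j$ is large, \eqref{basic} shows that $\overline B(x,400\rho)\times\{u_j(x)\}\subset U_\eps$ for all $x$. Apply Proposition \ref{key} with $v=\Mu_{\ge\rho'}f_j$ to the points with an optimal radius in $[\rho',\rho]$, and let $\rho'\to0$. This gives
$$\int_{S_j(\rho)}|\nabla u_j|\le C\sum_{t_k\le400\rho}\gamma_k(f_j)+C\,\Gamma_{f_j}(U_\eps).$$
Let $j\to\infty$, $\rho\to0$ and $\eps\to0$, in this order. The closed sets $U_\eps$ decrease to the set in \eqref{above}. So \eqref{S} follows from Lemma \ref{sum}, \eqref{usc} and \eqref{above}.

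For \eqref{L}, note that $\Mu_{\ge R}f$ converges uniformly to a constant $c_0$ as $R\to\infty$. This constant is $c_f$ if $d\ge2$ and $\max f(\pm\infty)$ if $d=1$. For large $R$ and $j$, Proposition \ref{key} with $v=\Mu_{\ge R}f_j$ therefore gives
$$\int_{L_j(R)}|\nabla u_j|\le C\sum_{t_k\ge100R}\gamma_k(f_j)+C\,\Gamma_{f_j}\big(\R^d\times[c_0-\eps,c_0+\eps]\big).$$
We conclude in the same way, since $\Gamma_f(\R^d\times\{c_0\})=0$.
\end{proof}

\subsection{The centered operator}
In this subsection $\M=M$. We treat large radii first.

\begin{lemma}\label{large}
Condition \eqref{L} holds.
\end{lemma}
\begin{proof}
It suffices to consider the points $x$ with an optimal ball $B$ of radius $r\ge R$. Those with $r\le|x|/20$ contribute at most $C|Df_j|(\{|y|>R\})$, by \eqref{loc2}. Let $E_k$ be the set of the remaining ones with $2^k\le r<2^{k+1}$, and put
$$a_k:=2^{-k}\int_{|y|\le50\cdot2^k}|y|\,d|Df_j|(y).$$
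For every unit vector $\theta$ there is a linear similarity field with $Y(x)=|x|\theta$ and $|Y(y)|\le|y|$ for all $y$. So \eqref{grad} gives
\begin{equation}\label{moment}
|x|\,|\nabla u_j(x)|\le C2^{k(1-d)}a_k\qquad\text{a.e.\ on }E_k\subset B(0,40\cdot2^k).
\end{equation}
If $d\ge2$, integration yields $\int_{E_k}|\nabla u_j|\le Ca_k$. If $d=1$, it yields the same bound for the part of $E_k$ where $|x|\ge2^{k-1}$. On the other part, \eqref{grad} with $Y=1$ shows that $2r|u_j'(x)|$ is within $4a_k$ of $p_k:=|Df_j([-2^{k-1},2^{k-1}])|$. If $p_k\le8a_k$, the bound follows at once. Otherwise $|u_j'|$ is comparable to $2^{-k}p_k$ there, and \eqref{moment} forces $|x|\le C2^ka_k/p_k$, so the bound follows again. Finally,
$$\sum_{2^{k+1}>R}a_k\le C\int\min\{1,|y|/R\}\,d|Df_j|(y),$$
which gives \eqref{L}.
\end{proof}

For small radii we study the balls close to a compact null set $K$ that carries part of the singular derivative of $f$. Write $\delta(x):=\dist(x,K)$. Call $x\notin K$ \emph{far} (for $f_j$) if $u_j(x)=M_{\le\delta(x)/10}f_j(x)$, and \emph{near} otherwise. A near point of $S_j(\rho)$ has an optimal radius in $(\delta(x)/10,\rho]$. Far points are controlled by \eqref{loc2}.

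The delicate case is $K\subset J_f$. Orient $J_f$ so that $f^+>f^-$, let $m:=(f^++f^-)/2$, and let $F_y$ be as in Lemma \ref{structure}. We call a compact set $K\subset J_f$ \emph{regular} if:
\begin{enumerate}
\item[(a)] $K$ lies in a Lipschitz graph, $Q$ is bounded on $K$, and $f^\pm$ and $\nu$ are continuous on $K$;
\item[(b)] there are constants $\lambda$ and $\beta>0$ with $m+2\beta\le\lambda\le f^+-2\beta$ on $K$;
\item[(c)] as $r\to0$, both $|f-F_y|_{B(y,r)}$ and $r^{1-d}(|Df|-\nu(y)\cdot Df)(B(y,r))$ tend to zero uniformly in $y\in K$.
\end{enumerate}
By rectifiability and the theorems of Lusin and Egorov, countably many regular sets cover $J_f$ up to an $\Hd$-null set. In the next two lemmas $K$ is regular, and constants may depend on $K$ and on the sequence.

\begin{lemma}\label{dichotomy}
For every $\eps>0$ there are $\rho>0$ and $j_0$ such that the following holds for $j\ge j_0$ and a.e.\ $x$. If $f_j$ has an optimal radius $r\in(\delta(x)/10,\rho]$ at $x$, and $y\in K$ is nearest to $x$, then either
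\begin{enumerate}
\item[(I)] $|u_j(x)-m(y)|\le\eps$ and $\nu(y)\cdot\nabla u_j(x)\ge\frac34|\nabla u_j(x)|$, or
\item[(II)] $|u_j(x)-f^+(y)|\le\eps$ and $r\le2\delta(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Otherwise there is a sequence of counterexamples with $j\to\infty$ and $r\to0$, at points where \eqref{grad} holds. We may assume that $y$ converges to $\bar y\in K$ and that $(x-y)/r$ converges to a point $\bar x$. By (a) and (c), the functions $f_j(y+r\,\cdot)$ converge in $L^1_{\rm loc}$ to $F:=F_{\bar y}(\bar y+\cdot)$, and their variation measures converge weakly to $|DF|$. The ball $B:=\overline B(\bar x,1)$ is optimal for $F$ at $\bar x$.

Write $t:=\bar x\cdot\nu(\bar y)$. If $t<0$, large radii give larger averages than $B$ does, and if $0<t<1$, small radii do. If $t\ge1$, then $u_j(x)\to f^+(\bar y)$ and $\delta(x)/r\to|\bar x|\ge1$, so (II) holds eventually. If $t=0$, then $u_j(x)\to m(\bar y)$ and $|DF|(\partial B)=0$. By \eqref{grad}, $r\nabla u_j(x)$ tends to $DF(B)/|B|$, a positive multiple of $\nu(\bar y)$. So (I) holds eventually. Each case gives a contradiction.
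\end{proof}

Let $T_j(\rho)$ be the set of points $x$ with $u_j(x)>\lambda$ at which $f_j$ has an optimal radius $r\le\rho$ with $\delta(x)/10<r\le2\delta(x)$. If these sets carried a fixed amount of variation, we could glue many of the functions $f_j$ together and violate \eqref{loc1}.

\begin{lemma}\label{top}
We have $\displaystyle\lim_{\rho\to0}\limsup_{j\to\infty}\int_{T_j(\rho)}|\nabla u_j|=0$.
\end{lemma}
\begin{proof}
Suppose that the upper limit exceeds some $c_1>0$ for every $\rho$. Let $\zeta_s:=\min\{1,(2-\delta/s)_+\}$. Integrating along lines transversal to the graph that contains $K$, we get $\int_{\{\delta<2s\}}|h|\le Cs\|h\|_{BV}$ for $s\le1$. Hence
\begin{equation}\label{cut}
\|\zeta_sh\|_{BV}\le C\|h\|_{BV},\qquad\|\zeta_sh\|_1\le Cs\|h\|_{BV}.
\end{equation}
By (c), we can fix $s>0$ such that $M_{\le s}f\le m+\beta/2$ on $K$. We will choose $j_1<j_2<\dots$ and $s_1:=1,s_2,\dots$ with $s_{n+1}\le s_n/2$, and set
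$$G_0:=f,\qquad G_n:=(1-\zeta_{s_n})G_{n-1}+\zeta_{s_n}f_{j_n}.$$
Then $G_n=f_{j_n}$ on $\{\delta\le s_n\}$, and $G_n-G_{n-1}=\zeta_{s_n}(f_{j_n}-f_{j_{n-1}})$, where $f_{j_0}:=f$. By \eqref{cut}, whatever the choices,
$$\var(G_n)\le C,\qquad\|G_p-G_n\|_1\le Cs_{n+1}\quad(p>n).$$
Also $|G_n-f|\le2^{-j_1}H$. We take $j_1$ so large that $M(G_n-f)\le\beta/2$ on $K$. Then $M_{\le s}G_n\le\lambda-\beta$ on $K$.

Suppose that $s_n$ has been chosen. By \eqref{basic}, if $\rho<\min\{s,s_n/20\}$ is small enough in terms of $s_n$, then $(G_n)_{B(x,r)}\le\lambda$ whenever $\delta(x)<10\rho$ and $s_n/2\le r\le s$. Choose $j_n$ with $\int_{T_{j_n}(\rho)}|\nabla u_{j_n}|>c_1$. At a point of $T_{j_n}(\rho)$, the functions $G_n$ and $f_{j_n}$ have the same averages for radii up to $s_n/2$. These radii include an optimal one, whose average exceeds $\lambda$. Therefore $M_{\le s}G_n=u_{j_n}$ on $T_{j_n}(\rho)$. By locality there is $s_n'>0$ such that
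$$|D(M_{\le s}G_n)|(\Omega_n)>c_1,\qquad\Omega_n:=\{s_n'<\delta<s_n\}.$$
If $s_{n+1}\le s_n'/4$, then for $p>n$ the function $G_p-G_n$ vanishes on $\{\delta\ge s_n'/2\}$. Hence $|M_{\le s}G_p-M_{\le s}G_n|\le C(s_n')^{-d}s_{n+1}$ on $\Omega_n$. By lower semicontinuity of the variation, we can choose $s_{n+1}$ so small that $|D(M_{\le s}G_p)|(\Omega_n)>c_1$ for all $p>n$, regardless of later choices.

The sets $\Omega_n$ are disjoint, so $\var(M_{\le s}G_p)\ge pc_1$. But summing \eqref{loc1} over a cover of $\R^d$ gives $\var(M_{\le s}G_p)\le C\var(G_p)\le C$, a contradiction.
\end{proof}

\begin{proposition}\label{small}
Condition \eqref{S} holds.
\end{proposition}
\begin{proof}
Suppose not. Along a subsequence there are $\rho_j\to0$ such that the masses of the measures
$$\mu_j:=|\nabla u_j-\nabla f|\,\one_{S_j(\rho_j)}\,dx$$
are bounded below. On $S_j(\rho_j)$ we have $u_j=M_{\le s}f_j$ as soon as $\rho_j\le s$. So \eqref{loc1} gives
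$$\mu_j(B(x,s))\le C|Df_j|(B(x,3s))+|Df|(B(x,s)).$$
By covering with balls, the sequence $\mu_j$ is bounded and tight, and a subsequence converges weakly to a measure $\mu\ne0$ with $\mu\le C|Df|$. We show that $\mu$ vanishes on each of the three parts of $Df$.

\emph{The absolutely continuous part.} For a.e.\ $x_0$, the vector $p:=\nabla f(x_0)$ satisfies $|Df-p\,dx|(B(x_0,s))=o(s^d)$. Centered averages reproduce linear functions, so $M_{\le s}f_j=p\cdot x+M_{\le s}(f_j-p\cdot x)$. By \eqref{loc1},
$$\mu(B(x_0,s))\le C|Df-p\,dx|(B(x_0,3s))=o(s^d).$$
Thus $\mu$ is singular with respect to Lebesgue measure.

\emph{The Cantor part.} By Theorem \ref{cantor} and Egorov's theorem, $|D^cf|$ is carried by countably many compact null sets $K$ with the following properties. The function $Q$ is bounded on $K$; $|f-f^*(y)|_{B(y,r)}\to0$ uniformly in $y\in K$; and $M_{\ge\rho}f\ge f^*+\beta$ on $K$ for some $\rho,\beta>0$.

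Let $x\in S_j(\rho_j)$ be near, with optimal radius $r\le\rho_j$, and let $y\in K$ be nearest to $x$. Then $B(x,r)\subset B(y,11r)$, so $u_j(x)\le f^*(y)+o(1)$ uniformly as $j\to\infty$. On the other hand, $u_j(x)\ge M_{\ge\rho}f_j(x)\ge f^*(y)+\beta-o(1)$. Hence for large $j$ all points of $S_j(\rho_j)\setminus K$ are far. By \eqref{loc2} with $U=\{0<\delta<2s\}$,
$$\mu(K)\le\mu(\{\delta<s\})\le C|Df|(\{0<\delta<2s\}),$$
and the right-hand side tends to zero with $s$.

\emph{The jump part.} Let $K$ be regular. For $\Hd$-a.e.\ $x_0\in K$ we have $|Df|(B(x_0,s)\setminus K)=o(s^{d-1})$. It suffices to show that $\mu(B(x_0,s))=o(s^{d-1})$ at these points, since $\Hd(K)<\infty$ and $\mu\le C|Df|$ then give $\mu(K)=0$.

Fix $0<\eps<\beta/2$, and take $\rho$ and $j_0$ from Lemma \ref{dichotomy}. Write $m_0:=m(x_0)$ and $\nu_0:=\nu(x_0)$, and put
$$I_j:=\big\{|u_j-m_0|\le2\eps,\ \nu_0\cdot\nabla u_j\ge\tfrac12|\nabla u_j|\big\}.$$
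Let $s$ be small and $j\ge j_0$. By Lemma \ref{dichotomy} and (a), for every $\rho'\le\rho$, a.e.\ near point of $S_j(\rho')\cap B(x_0,2s)$ lies in $I_j\cup T_j(\rho')$. By \eqref{loc2}, the integral of $|\nabla u_j|$ over the far points of $B(x_0,2s)$ is at most $C|Df_j|(B(x_0,4s)\setminus K)$. Taking $\rho'=\rho_j$ and using Lemma \ref{top}, we obtain
\begin{equation}\label{middle}
\mu(B(x_0,s))\le\limsup_j\int_{I_j\cap B(x_0,s)}|\nabla u_j|+o(s^{d-1}).
\end{equation}

Let $v_j$ be $u_j-m_0$ truncated to $[-3\eps,3\eps]$. Let $0\le\chi\le1$ be a smooth cutoff, equal to $1$ on $B(x_0,s)$ and supported in $B(x_0,2s)$, with $|\nabla\chi|\le C/s$. Integration by parts gives
$$\int\chi\,\nu_0\cdot dDv_j\le C\eps s^{d-1}.$$
We bound the left-hand side from below. On $I_j$ we have $\nu_0\cdot\nabla v_j\ge\frac12|\nabla u_j|$, and on $T_j(\rho)$ we have $\nabla v_j=0$. Almost every other point of $B(x_0,2s)$ is either far or outside $S_j(\rho)$, and in the latter case $|\nabla u_j|\le C\rho^{-d}$. By Lemma \ref{structure}, the singular part of $Dv_j$ is the jump part of $Df_j$ times a function with values in $[0,1]$. Its $\nu_0$-component is thus at least $-(|Df_j|-\nu_0\cdot Df_j)$. Consequently,
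\begin{align*}
\frac12\int_{I_j\cap B(x_0,s)}|\nabla u_j|&\le C\eps s^{d-1}+C|Df_j|(B(x_0,4s)\setminus K)\\
&\quad+C\rho^{-d}s^d+(|Df_j|-\nu_0\cdot Df_j)(B(x_0,2s)).
\end{align*}
Let $j\to\infty$ and then $s\to0$. By (c) and \eqref{middle}, $\limsup_{s\to0}s^{1-d}\mu(B(x_0,s))\le C\eps$, and $\eps$ is arbitrary.

We have shown that $\mu=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $f_j\to f$ in $BV(\R^d)$. By Lemma \ref{modulus} we may pass to a subsequence and assume that the functions are nonnegative and $\|f_j-f\|_{BV}\le4^{-j}$. Since $|u_j-u|\le\M(f_j-f)$, we have $u_j\to u$ in $L^1(B(0,1))$. The singular parts of $Du_j$ converge by Lemma \ref{structure}. Conditions \eqref{S} and \eqref{L} hold by Proposition \ref{unc} for $\Mu$, and by Lemma \ref{large} and Proposition \ref{small} for $M$. So the absolutely continuous parts converge by Proposition \ref{reduction}. Hence $\|u_j-u\|_{BV}\to0$. \qed

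\medskip
Corollary \ref{cor} follows from Theorems \ref{main} and \ref{bound} and Lemma \ref{structure}.

\subsection{Concluding remarks}
In \cite{CMP,GRK} the norm of $BV(\R)$ is defined with the pointwise variation. Theorem \ref{main} holds for that norm too. Indeed, the proof of Lemma \ref{structure} shows that, at every point, $u$ equals the smaller of its two one-sided approximate limits, and the same holds for $u_j$. So $u_j-u$ lies everywhere between its own one-sided approximate limits, and its pointwise variation equals $|D(u_j-u)|(\R)$.

Finally, a variant of the example in \cite{GRK} shows that Theorem \ref{main} cannot be upgraded to uniform continuity on bounded sets.

\begin{example}
Let $d=1$, $n\ge2$, and
$$f_n:=\frac1n\sum_{k=1}^n\one_{(4k-1,4k)},\qquad g_n:=f_n+\frac2n\one_{(-\infty,0)}.$$
Both sequences are bounded in $BV(\R)$ and $\|f_n-g_n\|_{BV}\to0$. However, $\var(\M f_n-\M g_n)\ge3/10$ for both operators.
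\end{example}

\noindent To see this, note that $\Mu g_n\equiv2/n$. Since $\int f_n=1$, we also have $Mg_n\equiv1/n$ on $[n/2,\infty)$. On the other hand, $\M f_n=1/n$ on each interval $(4k-1,4k)$ with $k\le n$, while $\M f_n(4k-\frac52)\le\frac2{5n}$. Summing over $n/2\le k\le n$ gives the claim.

\begin{thebibliography}{99}
\bibitem{AP} J. M. Aldaz and J. P\'erez L\'azaro, \emph{Functions of bounded variation, the derivative of the one dimensional maximal function, and applications to inequalities}, Trans. Amer. Math. Soc. \textbf{359} (2007).
\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.
\bibitem{CGM} E. Carneiro, C. Gonz\'alez-Riquelme and J. Madrid, \emph{Sunrise strategy for the continuity of maximal operators}, J. Anal. Math. \textbf{148} (2022).
\bibitem{CMP} E. Carneiro, J. Madrid and L. B. Pierce, \emph{Endpoint Sobolev and BV continuity for maximal operators}, J. Funct. Anal. \textbf{273} (2017).
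\bibitem{CKN} J. Cheeger, B. Kleiner and A. Naor, \emph{Compression bounds for Lipschitz maps from the Heisenberg group to $L_1$}, Acta Math. \textbf{207} (2011).
\bibitem{GR} C. Gonz\'alez-Riquelme, \emph{Continuity for the one-dimensional centered Hardy--Littlewood maximal operator at the derivative level}, J. Funct. Anal. (2023), arXiv:2109.09691.
\bibitem{GRK} C. Gonz\'alez-Riquelme and D. Kosz, \emph{BV continuity for the uncentered Hardy--Littlewood maximal operator}, J. Funct. Anal. (2021), arXiv:2009.05729.
\bibitem{GRK2} C. Gonz\'alez-Riquelme and D. Kosz, \emph{The maximal function of the Devil's staircase is absolutely continuous}, J. Geom. Anal. (2024).
\bibitem{HO} P. Haj\l asz and J. Onninen, \emph{On boundedness of maximal functions in Sobolev spaces}, Ann. Acad. Sci. Fenn. Math. \textbf{29} (2004).
\bibitem{Kin} J. Kinnunen, \emph{The Hardy--Littlewood maximal function of a Sobolev function}, Israel J. Math. \textbf{100} (1997).
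\bibitem{Kur} O. Kurka, \emph{On the variation of the Hardy--Littlewood maximal function}, Ann. Acad. Sci. Fenn. Math. \textbf{40} (2015).
\bibitem{Lah} P. Lahti, \emph{On the regularity of the maximal function of a BV function}, J. Differential Equations \textbf{300} (2021).
\bibitem{LW} P. Lahti and J. Weigt, \emph{The centered maximal operator removes the non-concave Cantor part from the gradient}, arXiv:2510.01936.
\bibitem{Long} Z. Long, \emph{Endpoint gradient bounds for centered convex maximal operators and probability kernels}, arXiv:2610.35760.
\bibitem{Lu1} H. Luiro, \emph{Continuity of the maximal operator in Sobolev spaces}, Proc. Amer. Math. Soc. \textbf{135} (2007).
\bibitem{Lu2} H. Luiro, \emph{The variation of the maximal function of a radial function}, Ark. Mat. \textbf{56} (2018).
\bibitem{OAI} OpenAI, \emph{An endpoint gradient bound for the centered disk maximal operator}, preprint, September 2026, \url{github.com/openai/math}.
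\bibitem{Tan} H. Tanaka, \emph{A remark on the derivative of the one-dimensional Hardy--Littlewood maximal function}, Bull. Austral. Math. Soc. \textbf{65} (2002).
\bibitem{W1} J. Weigt, \emph{Variation of the uncentered maximal characteristic function}, Rev. Mat. Iberoam. \textbf{38} (2022).
\bibitem{W2} J. Weigt, \emph{The variation of the uncentered maximal operator with respect to cubes}, J. Eur. Math. Soc., arXiv:2109.10747.
\end{thebibliography}

\end{document}
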